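\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\renewcommand{\thethmi}{\Alph{thmi}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Cubulability of hyperbolic groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides, given a presentation of a hyperbolic group, whether the group acts properly and cocompactly on a CAT(0) cube complex. To each Turing machine $M$ we effectively associate a torsion-free hyperbolic group $G_M$ with a finite $2$--dimensional classifying space. If $M$ halts, then $G_M$ is virtually compact special. If not, then a specified element of infinite order has a fixed point in every action of $G_M$ on a CAT(0) cube complex, of any dimension. It follows that virtual specialness, the virtual RFRS property and the existence of a proper cubical action are also undecidable for hyperbolic groups, and that no system of effectively checkable obstructions detects all non-cubulated hyperbolic groups.
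\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A hyperbolic group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Few properties carry more information. By work of Agol, Haglund and Wise~\cite{Agol,HW,Wise}, such a group is virtually special, so it is linear over $\mathbb Z$ and its quasiconvex subgroups are separable. Much effort has therefore gone into determining which hyperbolic groups are cubulated. The $C'(1/6)$ groups, closed hyperbolic $3$--manifold groups and hyperbolic free-by-cyclic groups are~\cite{WiseSC,BergeronWise,HagenWise}. Infinite Kazhdan groups and cocompact lattices in $\mathrm{PU}(n,1)$, $n\geq2$, are not~\cite{NibloRoller,DelzantPy}, and neither is the recently announced hyperbolic group that fails to be residually finite~\cite{OpenAI}.

Cubulations are closely tied to splittings. The panel collapse of Hagen and Touikan~\cite{HT} simplifies a cocompact cubical action, reducing it to an action on a tree when the hyperplanes are bounded. In the other direction, Wise's hierarchy theorem~\cite{Wise} assembles a cubulation from quasiconvex splittings. Since one can compute the JSJ decomposition of a hyperbolic group, and even solve the isomorphism problem~\cite{DG}, one might hope for a criterion that tells whether a given hyperbolic group is cubulated. We show that there is no effective one.

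\begin{thmi}\label{thmi:main}
There is an algorithm which, given a Turing machine $M$, outputs a finite presentation of a group $G_M$ and a generator $g_M\neq1$, with the following properties.
\begin{enumerate}
\item $G_M$ is hyperbolic and has a finite $2$--dimensional classifying space. In particular, it is torsion-free.
\item If $M$ halts on the blank tape, then $G_M$ is cubulated and virtually special.
\item If $M$ does not halt, then in every affine isometric action of $G_M$ on a Hilbert space, every point $\xi$ satisfies $\|g_M^n\xi-\xi\|=O(\log n)$. In particular, $g_M$ has a fixed point in every action of $G_M$ on a CAT(0) cube complex.
\end{enumerate}
\end{thmi}

Throughout, \emph{virtually special} means virtually the fundamental group of a compact special cube complex. In (3), there is no assumption of finite dimension, local finiteness or cocompactness.

The group $G_M$ always splits as a finite graph of virtually special hyperbolic groups with finitely generated free edge groups. What depends on $M$ is whether this splitting is acylindrical. We arrange that a nontrivial element can fix a long path in the Bass--Serre tree only if that path records a long computation, and that long computations obstruct cubulation. The main difficulty is that the obstruction must be assembled from pieces which are themselves cubulated.

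\subsection*{Recognition problems}
Any property which holds in case (2) and fails in case (3) is undecidable.

\begin{cori}\label{cori:list}
For each of the following properties, there is no algorithm that takes a finite presentation of a torsion-free hyperbolic group and decides whether the group has that property:
\begin{enumerate}[(a)]
\item being cubulated;
\item being virtually special;
\item acting properly on a CAT(0) cube complex, or on a finite-dimensional one;
\item virtually embedding in a right-angled Artin group;
\item being virtually RFRS;
\item acting properly and cocompactly on a proper geodesic median space.
\end{enumerate}
\end{cori}

It does not help to supply a hyperbolicity constant, since one can be computed from the presentation~\cite{Papasoglu}.

\subsection*{Obstructions and bounds}
If a torsion-free group is cubulated, then a naive search eventually verifies this. There is no such procedure on the other side.

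\begin{cori}\label{cori:re}
The finite presentations of non-cubulated torsion-free hyperbolic groups do not form a recursively enumerable set.
\end{cori}

We also show that the virtual homomorphisms to $\mathbb Z$ provided by specialness cannot be found in covers of computably bounded degree (Proposition~\ref{prop:index}).

\subsection*{Earlier work}
Many undecidability results for hyperbolic groups come from the Rips construction; see~\cite{BMS}. The closest to ours is the theorem of Belegradek and Osin that properties (T) and FA are undecidable for hyperbolic groups~\cite{BO}. These methods do not address cubulation: the classical Rips construction always yields a cubulated group, while the groups in~\cite{BO} always contain an infinite Kazhdan subgroup. Bridson and Wilton~\cite{BW} studied the recognition of virtually special \emph{cube complexes}, a problem which is trivial in the hyperbolic case by Agol's theorem. On the positive side, MacManus~\cite{MacManus} gives algorithms for detecting splittings over a given quasiconvex subgroup.

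Several ideas in the proof are borrowed. The recursion in Section~\ref{sec:programs} is a variant of Hooper's~\cite{Hooper}, and resembles that of the SMART machine~\cite{SMART}; we need a quantitative version, so we give a full proof. Kari~\cite{Kari} used Hooper's theorem to obtain undecidability in a hyperbolic setting, for tilings. The complex in Section~\ref{sec:mixer} is a twisted version of Davis's reflection construction~\cite{Davis}. Its pattern comes from Erd\H{o}s's deletion method~\cite{Erdos}, combined with Grothendieck's inequality as in~\cite{AlonNaor}.

\subsection*{Outline of the paper}
Section~\ref{sec:ingredients} contains the combination theorems that we use and an informal account of the construction. In Section~\ref{sec:programs} we replace $M$ by a stack program, and in Section~\ref{sec:transducers} we realise stack operations by maps between free groups. Section~\ref{sec:mixer} constructs the \emph{mixer}, the only vertex group that is not free. We define $G_M$ and prove parts (1) and (2) of Theorem~\ref{thmi:main} in Section~\ref{sec:group}. Part (3) is proved in Section~\ref{sec:hilbert}, and the corollaries in Section~\ref{sec:applications}.

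\section{Ingredients}\label{sec:ingredients}

\subsection{Combination theorems}
A family $(H_j)$ of subgroups of a group $V$ is \emph{malnormal} if $H_j\cap\gamma H_k\gamma^{-1}\neq1$, with $\gamma\in V$, implies that $j=k$ and $\gamma\in H_j$.

\begin{thm}[Martin; Groves--Manning]\label{thm:combination}
Let $G$ act cocompactly on a Gromov-hyperbolic CAT(0) cube complex, so that each cube is fixed pointwise by its stabiliser. Suppose that:
\begin{itemize}
\item the stabiliser of each cube is hyperbolic, virtually special, and quasiconvex in the stabiliser of each face of that cube;
\item the fixed sets of nontrivial elements have uniformly bounded diameter.
\end{itemize}
Then $G$ is hyperbolic and virtually special, and the cube stabilisers are quasiconvex in $G$.
\end{thm}

Hyperbolicity and quasiconvexity come from the acylindrical combination theorem of~\cite{Martin}, applied to the barycentric subdivision. Virtual specialness is then~\cite[Theorem D]{GM}, which for trees is Wise's hierarchy theorem. Recall also that virtually special hyperbolic groups are cubulated~\cite{Wise}.

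In the next lemma, each edge group is the fundamental group of a finite based graph, and $|g|$ is the length of the reduced based loop representing $g$.

\begin{lem}[Expanding graphs of groups]\label{lem:expanding}
Let $G$ be the fundamental group of a finite directed graph of torsion-free hyperbolic groups. Suppose that each edge group $D_e$ is free and embeds quasiconvexly, by $\iota_e$ in the initial vertex group and by $\phi_e$ in the terminal one. Suppose that at each vertex, with group $V$:
\begin{enumerate}
\item the subgroups $\phi_e(D_e)$, for $e$ incoming, form a malnormal family;
\item for $e$ incoming, $e'$ outgoing and $\gamma\in V$, there is $C$ such that $\iota_{e'}(g')=\gamma\phi_e(g)\gamma^{-1}$ implies $|g'|\geq2|g|-C$.
\end{enumerate}
Then $G$ is hyperbolic. Moreover, any segment of the Bass--Serre tree fixed by a nontrivial element is a union of at most two directed segments.
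\end{lem}

\begin{proof}
By (1), a nontrivial element cannot fix two edges pointing towards the same vertex. This gives the last statement.

By the Bestvina--Feighn theorem~\cite{BF}, it suffices to show the following flaring condition: for each $\rho$, in every $\rho$--thin essential annulus crossing three edge spaces whose middle loop $g$ is long enough, one of the outer loops has length at least $\frac32|g|$. The middle edge points towards a vertex, and by (1) the adjacent edge of the annulus at that vertex is outgoing. Thinness leaves finitely many possibilities for the conjugator $\gamma$ there. So (2) shows that the corresponding outer loop has length at least $2|g|-C(\rho)$.
\end{proof}

\subsection{Motivation}
This subsection is informal and is not used later. Suppose that $G$ acts on a Hilbert space, and that elements $t_i\in G$ conjugate a free subgroup $F$ into another free subgroup $F'$. If the generators of $F'$ move $\xi$ very little, then those of $F$ move each $t_i^{-1}\xi$ very little, but the estimate deteriorates because conjugation lengthens words. If we average the points $t_i^{-1}\xi$, however, the displacement vectors may cancel. The mixer is a cubulated group whose relations force so much cancellation that the estimate improves. A subgroup that can pass through arbitrarily many mixers will therefore have very slowly growing orbits.

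Between mixers we place gates, which let a loop through only as long as the path it follows is a valid computation. To check this, a loop must record the computation in special \emph{tape letters}. These letters cannot be averaged away, so we apply the averaging only to elements in which they occur as conjugators. The price is a weight which is exponential in the length of the conjugator, and the purpose of Section~\ref{sec:programs} is to make the computation slow enough that this price is affordable.

\section{Stack programs}\label{sec:programs}

\begin{defn}[Program, run, cost]
A \emph{program} consists of a finite set of \emph{stacks} $\tau$, with disjoint finite alphabets $\Sigma_\tau$, and a finite connected directed graph in which each edge is labelled $\mathrm{push}(\tau,s)$ or $\mathrm{pop}(\tau,s)$, with $s\in\Sigma_\tau$. A \emph{run} is a directed path, together with arbitrary finite initial contents of the stacks, such that each $\mathrm{pop}(\tau,s)$ finds $s$ on top of $\tau$. A run may start at any vertex. The program is \emph{mortal} if its runs have bounded length.

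Along any directed path, the pushes and pops on each stack are \emph{matched} like brackets, some remaining unmatched. A finite directed path underlies a run if and only if matched pushes and pops have the same symbol.

For a push $\sigma$ in a finite run, let $h(\sigma)$ be the greatest number of symbols that lie above the pushed symbol at any time while it is on its stack. The \emph{cost} of the run is $\sum_\sigma2^{h(\sigma)}$.
\end{defn}

\begin{prop}\label{prop:program}
There are an absolute constant $c\in\mathbb N$ and an algorithm which, given $M$, produces a program $\Pi$ and a vertex $v_0$ such that:
\begin{enumerate}
\item if $M$ halts, then $\Pi$ is mortal;
\item if $M$ does not halt, then for each $k\geq1$ there is a run from $v_0$ of length at least $k$ whose length and cost are at most $ck$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi_0$ be the usual two-stack simulation of $M$ on the blank tape. We arrange that it begins by pushing bottom markers and never pops a symbol that it did not push. It then has a unique maximal run from its start vertex, whose underlying path does not depend on the initial contents. The length $n_0$ of this run is finite exactly when $M$ halts.

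\textbf{The program.} The stacks of $\Pi$ are those of $\Pi_0$, two \emph{token stacks} $0,1$, each with its own symbols $\bullet,\#$, a \emph{log} whose symbols are $\#$ and the edges of $\Pi_0$, and a \emph{call stack}. There are two mutually recursive procedures $S_0,S_1$. Each has one local variable, a vertex of $\Pi_0$, which is initially the start vertex. With $\tau'=1-\tau$, the procedure $S_\tau$ is:
\begin{enumerate}
\setcounter{enumi}{-1}
\item Push $\#$ on $\tau'$ and on the log.
\item While $\tau$ has $\bullet$ on top: pop it; call $S_{\tau'}$; push $\bullet$ on $\tau'$.
\item While $\tau'$ has $\bullet$ on top: pop it; call $S_{\tau'}$; execute the next edge $e$ of $\Pi_0$ and push $e$ on the log.
\item While the log has an edge $e$ on top: pop it and undo $e$; call $S_{\tau'}$; push $\bullet$ on $\tau'$.
\item While $\tau'$ has $\bullet$ on top: pop it; call $S_{\tau'}$; push $\bullet$ on $\tau$.
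\item Pop $\#$ from $\tau'$ and from the log, and return.
\end{enumerate}
A loop is exited by popping $\#$ and pushing it back. To undo $e$, perform the inverse stack operation and set the local variable to the initial vertex of $e$. A call pushes on the call stack a symbol recording the current loop and local variable. A return from $S_{\tau'}$ pops such a symbol and resumes $S_\tau$ accordingly. This describes a finite labelled graph. Let $v_0$ be the entry vertex of $S_0$, and let $\Pi$ be the component containing $v_0$.

\textbf{Invocations.} The \emph{size} of an invocation of $S_\tau$ is the number of consecutive tokens $\bullet$ on top of $\tau$ when it is entered. Consider an invocation of size $n\leq n_0$ with $\#$ beneath these tokens. By induction on $n$, each of its four loops makes one call of each size $0,\ldots,n-1$, and it returns with the stacks as it found them. Its length $T(n)$ satisfies $T(n)=4\sum_{i<n}T(i)+O(n+1)$, with a positive last term, so $T(n)\asymp5^n$. If there is nothing beneath the tokens, it gets stuck at the end of loop (1). Here and below, the implied constants are absolute.

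\textbf{Mortality.} Suppose that $n_0<\infty$. An invocation of size $n_0+1$ gets stuck by the end of loop (2). A larger one calls an invocation of size $n_0+1$ after $n_0+1$ passes through loop (1). Fix a run, and call an invocation \emph{new} if its call occurs during the run, and \emph{old} otherwise. We have shown that new invocations last a bounded time, and that those which return have size at most $n_0$ and restore the stacks.

Within one loop of an old invocation, successive new calls have strictly monotone sizes. Hence only a bounded time can pass without a return from an old invocation. It remains to bound the number of these returns.

Suppose that the $j$th is a return from $S_{\tau'}$, and let $m_j$ be the number of tokens then on top of $\tau'$. Control passes to $S_\tau$, just after the call in one of its loops. Suppose that this invocation also returns. It first produces one token or log entry. Loops (2) and (3) exchange tokens and log entries one for one, and loop (4) moves all the tokens on top of $\tau'$ to $\tau$. So $m_{j+1}\geq m_j+1$. Also, the test of loop (4) is at some point reached with at least $m_j$ tokens on top of $\tau'$. If $m_j\geq1$, this produces a new call of size at least $m_j-1$, which returns. So $m_j\leq n_0+1$. Hence there are at most $n_0+3$ old returns, and $\Pi$ is mortal.

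\textbf{Cost.} Suppose that $n_0=\infty$. We claim that during an invocation of $S_\tau$ of size $n$, the height of $\tau$ stays between $0$ and $n+1$ below its initial value, and the height of every other stack stays between $0$ and $n+1$ above its initial value. Here we regard a call symbol as pushed and popped by the caller. Indeed, on entering a call of size $i$, the stack $\tau$ is at least $i+1$ below its initial height, $\tau'$ is exactly $i+1$ above, and each remaining stack is at most $n-i$ above. The claim follows by induction. In particular, at most $n+1$ of the symbols pushed during the invocation outlive it.

Now start at $v_0$ with $n$ tokens above $\#$ on stack $0$, and stop just before the final return. Charge each push to the innermost invocation during which its symbol is both pushed and popped, or to the outermost invocation if the symbol is never popped. An invocation of size $i$ is charged only for its own pushes and for symbols that outlive one of its $4i$ calls. There are $O((i+1)^2)$ of these, and each has $h\leq i+1$. There are at most $5^{n-i}$ invocations of size $i$. So the cost is
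\[O\Big(\sum_{i\leq n}5^{n-i}(i+1)^22^i\Big)=O(5^n).\]
Taking the least $n$ for which this run has length at least $k$ proves (2).
\end{proof}

\section{Stack operations in free groups}\label{sec:transducers}

Fix the program $\Pi$. For each stack, let $X_\tau=\Sigma_\tau\sqcup\{x_\tau\}$, where $x_\tau$ is a new letter. The elements of $X=\bigsqcup_\tau X_\tau$ are \emph{tape letters}. Let $B=\{b_1,b_2\}$, and let $B'$ be a finite set, to be chosen in Section~\ref{sec:mixer}. Their elements are \emph{pad letters}. Let $F$ and $F'$ be the free groups on $X\sqcup B$ and $X\sqcup B'$. For $s\in\Sigma_\tau$, put $\eta_s=x_\tau sx_\tau$.

\begin{defn}[Transducers]
A \emph{transducer} is one of the following based graphs $(Z,o)$. Each edge $e$ is directed, is labelled by a letter, and has an \emph{output} $\omega(e)$, which is a positive word in $X$. Unless stated otherwise, an edge labelled by a tape letter outputs that letter, and an edge labelled by a pad letter has empty output.
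\begin{itemize}
\item The \emph{recoder} is the rose on $X\sqcup B'$.
\item The transducer $\mathrm{push}(\tau,s)$ is the rose on $X\sqcup B$. The edge labelled $x\in X_\tau$ outputs $xx$. The two pad edges are called \emph{spawning}.
\item The transducer $\mathrm{pop}(\tau,s)$ has, for each $x\in X_\tau$, a \emph{petal} $o\to o_x\to o$ with both edges labelled $x$. It has a \emph{tail}, which is a path labelled $sx_\tau$ attached only at its initial vertex $o_{x_\tau}$. Finally, every vertex carries a loop for each letter of $(X-X_\tau)\sqcup B$. The first edge of each petal and both edges of the tail have empty output.
\end{itemize}
\end{defn}

The labels define an immersion of $Z$ in a rose, so $\pi_1(Z,o)$ is a subgroup of $F$ or $F'$. Every nonempty output ends with the label of its edge.

\begin{defn}[Marking]
Consider a finite family of transducers, with $n$ edges in total. Let $\ell\geq2$ be least such that $2^\ell\geq12\ell n$, and put $L=4\ell$, so that $L=O(\log(n+2))$. By cutting up a de Bruijn word of order $\ell$, choose positive words $u_e,u'_e,u''_e$ of length $L$ in $B$, called \emph{markers}, so that no word of length $\ell$ occurs twice among them. Put
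\[
\phi(e)=\begin{cases}u_e\,\eta_s\,u'_e\,\eta_s^{-1}\,u''_e&\text{if $e$ is a spawning edge of }\mathrm{push}(\tau,s),\\ u_e\,\omega(e)&\text{otherwise.}\end{cases}
\]
This defines $\phi$ on paths, and a homomorphism $\phi:\pi_1(Z,o)\to F$ for each member $Z$ of the family.
\end{defn}

\begin{lem}\label{lem:marking}
If $\gamma$ is a reduced path, then freely reducing $\phi(\gamma)$ removes no tape letter, and removes fewer than $\ell$ letters from each end of each marker. The same holds for cyclic reduction if $\gamma$ is closed and cyclically reduced. In particular, $|\phi(g)|\geq2|g|$ for $g\in\pi_1(Z,o)$. Moreover, the subgroups $\phi(\pi_1(Z,o))$ form a malnormal family in $F$.
\end{lem}

\begin{proof}
Each $\phi(e)$ begins and ends with a positive letter, so cancellation occurs only at subpaths $e^{-1}e'$ and $ee'^{-1}$ with $e\neq e'$. Distinct markers have no common subword of length $\ell$. If $\phi(e)$ and $\phi(e')$ both end in tape letters, these are the labels of $e$ and $e'$, which differ when the two edges have the same terminal vertex. This proves the statements about reduction. At least $2\ell$ letters of each marker survive.

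Suppose that $g\neq1$ lies in $a\phi(\pi_1Z)a^{-1}\cap a'\phi(\pi_1Z')a'^{-1}$. Its axis in the Cayley tree of $F$ then has two decompositions into tape letters and remnants of markers. Since remnants have length at least $2\ell$, any remnant of the first decomposition overlaps one of the second in at least $\ell$ letters. The overlap must come from the same position in the same marker, belonging to some edge $e$. Hence $Z=Z'$, and $a\phi(\gamma)=a'\phi(\gamma')$ for two paths $\gamma,\gamma'$ from $o$ to the initial vertex of $e$. So $a^{-1}a'\in\phi(\pi_1Z)$.
\end{proof}

To \emph{apply} $Z$ to a nontrivial cyclically reduced cyclic word is to choose a closed path $\gamma$ in $Z$ with that label, if there is one, and to form the cyclic reduction of $\phi(\gamma)$.

\begin{lem}[Loops remember the stacks]\label{lem:gate}
Suppose that a sequence of operations is applied to a nontrivial cyclic word. Suppose that each operation either is the application of a push or pop transducer, or leaves the cyclic sequence of tape letters unchanged. If every push is applied to a word containing a pad letter, then matched pushes and pops have the same symbol.
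\end{lem}

\begin{proof}
Fix $\tau$. Say that a cyclic word $g$ \emph{displays} a positive word $w$ in $X_\tau$ if some subword of some power $g^n$, $n\in\mathbb Z$, becomes $w$ after deleting the letters outside $X_\tau$ and freely reducing. Let $\Delta$ be the substitution $x\mapsto xx$ on $X_\tau$. We prove the following by induction: if the pushes on $\tau$ that have not yet been matched have symbols $s_1,\ldots,s_r$, in that order, then the current word displays $\Delta^{r-j}(\eta_{s_j})$ for each $j$.

By Lemma~\ref{lem:marking}, tape letters never cancel. So operations other than those on $\tau$ preserve this property. A $\mathrm{push}(\tau,s)$ turns a displayed word $w$ into $\Delta(w)$, and any pad letter makes the new word display $\eta_s$.

Now suppose that $Z=\mathrm{pop}(\tau,s)$ is applied, with $r\geq1$. Since $Z$ immerses in a rose, each displayed word labels a directed path in the petals and tail. In a path labelled $x_\tau s_rx_\tau$, the middle edge cannot lie in a petal, because the only $X_\tau$--edges at $o_{s_r}$ are labelled $s_r$. So it lies in the tail, and $s=s_r$.

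For $j<r$, the word $w=\Delta^{r-j-1}(\eta_{s_j})$ contains distinct consecutive letters $x,y$, so $\Delta(w)$ contains $xxyy$. No edge of the tail lies on a directed path labelled by the square of a letter. So a path labelled $\Delta(w)$ is at $o$ between $xx$ and $yy$. As $Z$ is immersed, this determines the path: it runs around whole petals and outputs $w$. Hence the new word displays $w$.
\end{proof}

\section{The mixer}\label{sec:mixer}

\subsection{A graph on the affine plane}
Let $P=(X\sqcup B)\times\{1,\ldots,5\}$ be the set of \emph{slots}. Let $q\geq|P|$ be prime, let $I=\mathbb F_q^2$, and assign to the slots distinct directions in this plane. Write $\lambda(i,p)$ for the line through $i\in I$ in direction $p$. We take $B'$ to be the set of these $|P|q$ lines, and we put $\delta=3q^{-1/24}$. Hilbert spaces are real, and $\avg$ denotes a uniform average.

\begin{lem}\label{lem:graph}
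For all large $q$, there is a simple graph $\mathcal G=(I,E)$ of girth at least $5$ with the following properties. We have $E=\bigsqcup_{p\in P}E_p$, where each edge in $E_p$ joins two points on a line of direction $p$. For each $p$, and any unit vectors $(v_i)_{i\in I}$ in a Hilbert space,
\begin{equation}\label{eq:graph}
\avg_{\lambda\parallel p}\Big\|\avg_{i\in\lambda}v_i\Big\|^2\leq\delta^2+2q^{-9/4}\sum_{\{i,j\}\in E_p}\langle v_i,v_j\rangle .
\end{equation}
Such a graph can be found by a finite search.
\end{lem}

\begin{proof}
Join each pair of points lying on a line of $B'$, independently, with probability $\rho=q^{-3/4}$. For each $p$, let $N^p$ be the $I\times I$ matrix whose $(i,j)$ entry is $\mathbf 1_{\{i,j\}\in E}-\rho$ if $i\neq j$ lie on a line of direction $p$, and is $0$ otherwise. For $x,y\in\{\pm1\}^I$, the number $x^TN^py$ is a sum of independent centred variables, each bounded by $2$, with total variance at most $2q^{9/4}$. By Bernstein's inequality,
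\[\mathbb P\big(|x^TN^py|>q^{13/6}\big)\leq2\exp(-q^{25/12}/6).\]
There are only $|P|4^{q^2}$ triples $(p,x,y)$. Also, the expected number of cycles of length $3$ or $4$ is at most $q^2(|P|q)^2\rho^3+q^2(|P|q)^3\rho^4=O(q^2)$.

So for large $q$ there is an outcome in which $|x^TN^py|\leq q^{13/6}$ for all $p,x,y$, and which has at most $q^{13/6}$ such cycles. Delete an edge from each of them. The new graph has girth at least $5$ and satisfies $|x^TN^py|\leq3q^{13/6}$ for all $p,x,y$. These two conditions can be checked mechanically.

Grothendieck's inequality, whose real constant is less than $2$, now gives $|\sum_{i,j}N^p_{ij}\langle v_i,v_j\rangle|\leq6q^{13/6}$. Hence
\[\rho\sum_{\lambda\parallel p}\Big\|\sum_{i\in\lambda}v_i\Big\|^2\leq\rho q^2+6q^{13/6}+2\sum_{\{i,j\}\in E_p}\langle v_i,v_j\rangle.\]
Dividing by $\rho q^3=q^{9/4}$ yields~\eqref{eq:graph}.
\end{proof}

\subsection{Building the space $\mathbf A$}
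Orient the edges of $\mathcal G$ arbitrarily. Let $\Omega=\{\pm1\}^E$. For $a\in\Omega$, let $\epsilon(i,p,a)$ be the product of the coordinates $a_\mu$ over the edges $\mu\in E_p$ with head $i$. Thus, if $\mu=\{i,j\}\in E_p$, changing the sign of $a_\mu$ changes the sign of $\epsilon(i,p,a)\epsilon(j,p,a)$.

Let $\Gamma$ be the rose on $X\sqcup B$, subdivided as follows. The loop $s$ consists of five \emph{slot edges} $(s,1),\ldots,(s,5)$, followed, if $s\in X$, by one edge labelled $s$. Let $m_p$ be the midpoint of the slot edge $p$. Let $R$ be the rose on $X\sqcup B'$. For $i\in I$ and $a\in\Omega$, define $f_{i,a}:\Gamma\to R$ by sending the slot edge $p$ to $\lambda(i,p)^{\epsilon(i,p,a)}$, and each other edge to its label. We also write $f_{i,a}:F\to F'$ for the induced homomorphism.

The map $f_{i,a}$ is injective on edges, so it is an immersion. Hence $|f_{i,a}(g)|\geq5|g|$, and $f_{i,a}$ preserves the sequence of tape letters of a reduced word.

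An \emph{$i$--face} is a face of $[-1,1]^E$ whose free coordinates are exactly the edges of $\mathcal G$ at $i$. Let $Q(i,a)$ be the $i$--face containing $a$. Let $\mathbf C$ be the union of all $i$--faces, for all $i$. It contains the $1$--skeleton of $[-1,1]^E$.

\begin{defn}[Sheets, mixer]
Take a copy $R_a$ of $R$ for each $a\in\Omega$, and a \emph{sheet} $\Gamma\times Q$ for each pair $(i,Q)$, where $Q$ is an $i$--face. Form a space $\mathbf A$ by making the following identifications.
\begin{itemize}
\item For each vertex $a$ of $Q$, attach $\Gamma\times\{a\}$ to $R_a$ by $f_{i,a}$.
\item For each $1$--cube $e$ of $\mathbf C$, with free coordinate $\{i,j\}\in E_p$, identify the copies of $\{m_p\}\times e$ in the two sheets $(i,Q)$ and $(j,Q')$ with $e\subset Q\cap Q'$.
\end{itemize}
These are compatible, since $f_{i,a}(m_p)$ and $f_{j,a}(m_p)$ are both the midpoint of the loop $\lambda(i,p)=\lambda(j,p)$. The \emph{mixer} is the group $A=\pi_1\mathbf A$.
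\end{defn}

The projection $\mathbf A\to\mathbf C$ has fibre $R$ over a vertex, $\Gamma\vee\Gamma$ over the interior of a $1$--cube, and $\Gamma$ over the interior of any higher cube.

\subsection{Strands and mirrors}
In this subsection we fix $a\in\Omega$. For a subtree $\mathcal T$ of $\mathcal G$, let $\Gamma_{\mathcal T}$ consist of a copy of $\Gamma$ for each vertex of $\mathcal T$, with the copies $i$ and $j$ joined at $m_p$ whenever $\{i,j\}\in E_p$ is an edge of $\mathcal T$. The maps $f_{i,a}$ define a map $\Gamma_{\mathcal T}\to R$. Given $J\subset I$, call a letter of $B'$ \emph{$J$--private} if, as a line, it contains exactly one point of $J$.

\begin{lem}\label{lem:private}
Suppose that $|J|\leq5$ and that the vertices of $\mathcal T$ lie in $J$. Then $\pi_1\Gamma_{\mathcal T}\to F'$ is injective, and the cyclic reduction of every nontrivial element of the image contains a $J$--private letter.
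\end{lem}

\begin{proof}
Two points lie on at most one line. So each loop of each copy of $\Gamma$ has, among its five slot edges, one with a $J$--private label. Choose one such edge in each loop. The chosen labels occur nowhere else in $\Gamma_{\mathcal T}$, and the complement of the chosen edges is a maximal tree. The associated basis of $\pi_1\Gamma_{\mathcal T}$ maps to elements $u\lambda^{\pm1}u'$, one for each chosen label $\lambda$, where $u,u'$ involve no chosen label. Together with the unchosen letters, these form a basis of $F'$. Both statements follow.
\end{proof}

Let $T$ be the Cayley tree of $F'$. A \emph{strand of type $i$} is the image of a lift $\widetilde\Gamma\to T$ of $f_{i,a}$. Since $f_{i,a}$ is injective on edges, each edge of $T$ lies in at most one strand of each type.

Let $\mathcal S$ be the graph whose vertices are the strands, and in which strands of types $i,j$ with $\{i,j\}\in E_p$ are joined once for each edge labelled $\lambda(i,p)$ that they share. Then $F'$ acts on $\mathcal S$ with quotient $\mathcal G$. By Lemma~\ref{lem:private}, if $\mathcal T$ has at most five vertices, each component of its preimage in $\mathcal S$ is a copy of the Bass--Serre tree of the free product $\pi_1\Gamma_{\mathcal T}$. So this preimage is a forest. A \emph{mirror of type} $\mu\in E$ is a component of the preimage of the closed edge $\mu$. Mirrors of type $\mu$ correspond to cosets of the image of $\pi_1\Gamma_\mu$.

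\begin{lem}\label{lem:mirrors}
\begin{enumerate}
\item The incidence graph of strands and mirrors has girth at least $10$.
\item Let $g\in F'$ be nontrivial. If $g$ stabilises a strand, then it stabilises no other strand, and the mirrors that it stabilises are those containing this strand. Otherwise, $g$ stabilises at most one mirror.
\end{enumerate}
\end{lem}

\begin{proof}
A shorter cycle would involve at most four mirrors. Their types span a connected subgraph of $\mathcal G$ with at most four edges, which is a tree since $\mathcal G$ has girth at least $5$. The mirrors are thus edge-disjoint subtrees of a forest, and cannot form a cycle. This proves (1).

Suppose that $g$ stabilises $O\neq O'$, each of which is a strand or a mirror. Let $J$ be the set of types of their strands. The axis of $g$ lies in the union of the strands of $O$, and in that of $O'$. By Lemma~\ref{lem:private}, the axis contains an edge with a $J$--private label. Only one strand with type in $J$ passes through that edge, so $O$ and $O'$ have a strand in common. It is unique by (1), so $g$ stabilises it. This gives (2).
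\end{proof}

\subsection{Properties of the mixer}
By Lemma~\ref{lem:private}, the maps between the fibres of $\mathbf A\to\mathbf C$ are $\pi_1$--injective. So $A$ is the fundamental group of a complex of finitely generated free groups over $\mathbf C$; see~\cite{Corson} and~\cite[III.$\mathcal C$]{BH}.

In the local development at $a$, the link has a vertex for each mirror and a simplex for each strand, spanned by the mirrors containing that strand. These simplices are glued along vertices. By Lemma~\ref{lem:mirrors}(1), the link is simplicial, and each cycle of length $3$ or $4$ lies in a simplex. So the link is flag and has no induced square.

By~\cite[III.$\mathcal C$.4.17]{BH}, the complex of groups is developable, and $A$ acts on a CAT(0) cube complex $\Psi$ with quotient $\mathbf C$. By Gromov's no-square criterion~\cite[4.2.C]{Gromov}, $\Psi$ is hyperbolic. The universal cover $\widetilde{\mathbf A}$ projects equivariantly to $\Psi$, and the fibres are trees. Each lift $\widetilde\Gamma\times Q$ of a sheet projects to a cube. The lifted sheets meeting the tree over a vertex correspond bijectively to the strands in that tree.

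Choose a based lift $T_a$ of each $R_a$, and a based lift $\widetilde\Gamma\times Q$ of each sheet. These determine a copy $F'_a\leq A$ of $F'$ and embeddings $\theta_{i,Q}:F\to A$. For $Q=Q(i,a)$, let $t_{i,a}\in A$ carry the base point of $\widetilde\Gamma\times\{a\}$, in the chosen lift of $(i,Q)$, to that of $T_a$. Then
\begin{equation}\label{eq:conj}
t_{i,a}\,\theta_{i,Q}(g)\,t_{i,a}^{-1}=f_{i,a}(g)\in F'_a\qquad(g\in F).
\end{equation}
Let $\tilde e$ be an edge of $\widetilde\Gamma$ over the slot edge $p$. Let $\gamma_{i,a}(\tilde e)\in A$ be the element that carries the midpoint of $\tilde e\times\{a\}$, in the same lifted sheet, to the midpoint of the edge $[1,\lambda(i,p)]$ of $T_a$.

\begin{prop}[The mixer]\label{prop:mixer}
\begin{enumerate}
\item $A$ is hyperbolic and virtually special, and has a finite $2$--dimensional classifying space. The subgroups $F'_a$ and $\theta_{i,Q}(F)$ are quasiconvex.
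\item The subgroups $\theta_{i,Q}(F)$ form a malnormal family.
\item If $g\neq1$ and $\gamma\theta_{i,Q}(g)\gamma^{-1}\in F'_a$, then $a\in Q$ and $\gamma\in F'_at_{i,a}$.
\item If $\mu=\{i,j\}\in E_p$ and $\tilde e$ lies over $p$, then $\gamma_{i,a}(\tilde e)^{-1}\gamma_{j,a}(\tilde e)$ does not depend on the coordinate $a_\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
The fixed set in $\Psi$ of a nontrivial element is a convex subcomplex. By Lemma~\ref{lem:mirrors}(2), if the element stabilises a lifted sheet, then its fixed set is the corresponding cube, and it stabilises no other lifted sheet. Otherwise the fixed set has at most one edge. This proves (2). It also proves (3), since the cube of the chosen lift of $(i,Q)$ has a vertex over $a$ only if $a\in Q$, and the tree over that vertex is then $t_{i,a}^{-1}T_a$.

Theorem~\ref{thm:combination} now gives all of (1) except the classifying space. The space $\widetilde{\mathbf A}$ is a complex of trees over the contractible complex $\Psi$, so $\mathbf A$ is aspherical. Each sheet $\Gamma\times Q$ is attached to the rest of $\mathbf A$ along a graph. Up to homotopy equivalence relative to this graph, we may replace the sheet by the mapping cylinder of the projection from the graph to $\Gamma$. The result is a finite $2$--complex.

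For (4), let $e$ be the $1$--cube of $\mathbf C$ at $a$ with free coordinate $\mu$, and let $m$ be the midpoint of $\tilde e$. The arcs $\{m\}\times e$ in the chosen lifts of the sheets $(j,Q(j,a))$ and $(i,Q(i,a))$ cover the same arc of $\mathbf A$. The element $\gamma_{i,a}(\tilde e)^{-1}\gamma_{j,a}(\tilde e)$ is the deck transformation taking the first to the second, whichever endpoint of $e$ is used to compute it.
\end{proof}

\section{Assembling the group $G_M$}\label{sec:group}

\begin{defn}[Block]
A \emph{block of depth $0$} is a single vertex with group $F$, which is both its \emph{root} and its only \emph{leaf}. A \emph{block of depth $k+1$} is the directed graph of groups consisting of:
\begin{itemize}
\item a root with group $F$, and a vertex with group $A$;
\item for each sheet $(i,Q)$, an edge from the root to the $A$--vertex, with edge group $F$ and edge maps $\mathrm{id}$ and $\theta_{i,Q}$;
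\item for each $a\in\Omega$, a separate block of depth $k$, and an edge from the $A$--vertex to the root of that block. Its edge group $F'$ is identified with $F'_a\leq A$, and maps to $F$ by the recoder, marked as a family with one member.
\end{itemize}
Its leaves are those of the blocks of depth $k$.
\end{defn}

Let $L_1$ be the marker length of the recoder. Since $L_1=O(\log q)$, we can find $q$ and $\mathcal G$ as in Lemma~\ref{lem:graph} with
\begin{equation}\label{eq:q}
75\,\delta L_1\leq\tfrac12 .
\end{equation}

Now take a block of depth $K\geq1$ for each vertex of $\Pi$. For each edge $v\to v'$ of $\Pi$ and each leaf of the block of $v$, add an \emph{instruction edge} from that leaf to the root of the block of $v'$. Its group is $\pi_1(Z,o)$, where $Z$ is a new copy of the transducer named by the label of $v\to v'$. This group maps to the leaf group by inclusion, and to the root group by $\phi$. All the transducers entering a given root are marked together, as one family.

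Let $L_2$ be the greatest marker length used on instruction edges. A block has $|\Omega|^K$ leaves, so $L_2=O(K)$ once $\Pi$ and $\mathcal G$ are fixed. We can therefore choose $K$ with
\begin{equation}\label{eq:K}
5L_2\,2^{-K}\leq2^{-(3c+1)},
\end{equation}
where $c$ is the constant of Proposition~\ref{prop:program}.

Let $G_M$ be the fundamental group of the resulting graph of groups, and let $g_M$ be the element $b_1$ of the root group of the block of $v_0$. Every choice was effective, so a presentation of $G_M$, with $g_M$ as a generator, can be computed from $M$.

\begin{proof}[Proof of Theorem~\ref{thmi:main}(1)]
We check the hypotheses of Lemma~\ref{lem:expanding}. Finitely generated subgroups of free groups are quasiconvex, and Proposition~\ref{prop:mixer}(1) gives quasiconvexity at the $A$--vertices.

At an $F$--vertex, the incoming maps come from a single marked family, and the outgoing maps preserve length. So both conditions follow from Lemma~\ref{lem:marking}.

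At an $A$--vertex, malnormality is Proposition~\ref{prop:mixer}(2). Suppose that $g'=\gamma\theta_{i,Q}(g)\gamma^{-1}\in F'_a$, with $g\neq1$. By Proposition~\ref{prop:mixer}(3), $\gamma=ut_{i,a}$ with $u\in F'_a$. Then $g'=uf_{i,a}(g)u^{-1}$, so $|g'|\geq5|g|-2|u|$.

Hence $G_M$ is hyperbolic. The vertex groups have finite classifying spaces of dimension at most $2$, and the edge groups are finitely generated and free, so $G_M$ has a finite $2$--dimensional classifying space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:main}(2)]
Suppose that $g\neq1$ fixes a directed segment of the Bass--Serre tree, starting over the root of a block of depth $K$. Every $(2K+1)$st edge of the segment is an instruction edge, and these edges spell out a directed path in $\Pi$.

Along the segment, $g$ determines cyclic words in the successive copies of $F$ and $F'$. Crossing an $A$--vertex applies some $f_{i,a}$, by Proposition~\ref{prop:mixer}(3), and the next edge applies a recoder. Neither changes the sequence of tape letters, and the result contains a pad letter. Crossing an instruction edge applies its transducer. By Lemma~\ref{lem:gate}, the path in $\Pi$ underlies a run.

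If $M$ halts, then $\Pi$ is mortal, so directed segments fixed by nontrivial elements have bounded length. By the last statement of Lemma~\ref{lem:expanding}, so do all fixed segments. The vertex and edge groups are hyperbolic and virtually special. Theorem~\ref{thm:combination}, applied to the Bass--Serre tree, shows that $G_M$ is virtually special, and hence cubulated.
\end{proof}

\section{Actions on Hilbert spaces}\label{sec:hilbert}

Fix an affine isometric action of $G_M$ on a Hilbert space, with linear part $\pi$. We regard the vertex groups as subgroups of $G_M$. Each edge $e$ of the graph of groups then has a \emph{stable letter} $s$, possibly trivial, with $s\,\iota_e(g)\,s^{-1}=\phi_e(g)$.

\begin{defn}[Tape tree, displacement]
A \emph{tape tree} is a finite rooted tree $Y$ whose edges are directed away from the root, and each have a label in $X$ and a length which is at least $1$. For a vertex $y$, let $w_y$ and $d(y)$ be the label and the length of the path from the root to $y$. If $V\leq G_M$ is one of our copies of $F$ or $F'$, put
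\[D_V(\xi,Y)=\max_{y,b}\ 2^{-d(y)}\,\big\|w_ybw_y^{-1}\xi-\xi\big\|,\]
where $b$ ranges over the pad letters of $V$, and words are evaluated in $V$.
\end{defn}

Write $e^-$ for the initial vertex of an edge $e$. Since lengths are at least $1$, summing over the edges on the path from the root to $y$ gives
\begin{equation}\label{eq:geom}
\sum_e2^{d(e^-)}\leq2^{d(y)}.
\end{equation}

\subsection{Crossing a mixer}

\begin{lem}[Averaging]\label{lem:average}
Consider an $A$--vertex. Let $V\cong F$ be the group of the preceding vertex, and let $s_{i,Q}$ be the stable letters of the edges between them. Let $Y$ be a tape tree, and let $(\xi_a)_{a\in\Omega}$ be points with $D_{F'_a}(\xi_a,Y)\leq D$. Then the point
\[\xi=\avg_{i\in I,\ a\in\Omega}\ (t_{i,a}s_{i,Q(i,a)})^{-1}\xi_a\]
satisfies $D_V(\xi,Y)\leq15\,\delta D$.
\end{lem}

\begin{proof}
Write $s_{i,a}=s_{i,Q(i,a)}$, and let $g=w_ybw_y^{-1}\in V$. By~\eqref{eq:conj},
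\[g\xi-\xi=\avg_{i,a}\ \pi(t_{i,a}s_{i,a})^{-1}\big(f_{i,a}(g)\xi_a-\xi_a\big).\]

\textbf{Splitting into slots.} Let $\tilde e_1,\ldots,\tilde e_N$ be the slot edges crossed by the based lift of $g$ to $\widetilde\Gamma$. Each edge $e$ on the path to $y$ accounts for ten of them, and for these we put $y_r=e^-$. The letter $b$ accounts for five more, and for these we put $y_r=y$. By~\eqref{eq:geom}, $\sum_r2^{d(y_r)}\leq15\cdot2^{d(y)}$. Let $p_r$ be the slot of $\tilde e_r$, and let $\nu_r=\pm1$ be the direction in which it is crossed. None of these data depends on $(i,a)$.

For fixed $(i,a)$, we have
\[f_{i,a}(g)=\prod_{r=1}^Ng_r^{\,\nu_r\epsilon(i,p_r,a)},\qquad g_r=w_{y_r}\lambda(i,p_r)w_{y_r}^{-1}\in F'_a.\]
Let $n_r$ be the product of the first $r-1$ factors if the $r$th exponent is $+1$, and of the first $r$ factors otherwise. Telescoping gives
\[f_{i,a}(g)\xi_a-\xi_a=\sum_r\nu_r\,\epsilon(i,p_r,a)\,\pi(n_r)(g_r\xi_a-\xi_a).\]
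The element $t_{i,a}$ carries $\tilde e_r\times\{a\}$ to the edge $n_rw_{y_r}\cdot[1,\lambda(i,p_r)]$ of $T_a$. So $\gamma_{i,a}(\tilde e_r)=(n_rw_{y_r})^{-1}t_{i,a}$. It follows that, for any unit vector $v$,
\begin{equation}\label{eq:split}
\langle g\xi-\xi,v\rangle=\sum_r\nu_r\ \avg_a\ \avg_{\lambda\parallel p_r}\Big\langle z^r_{a,\lambda},\ \avg_{i\in\lambda}v^r_{i,a}\Big\rangle,
\end{equation}
where
\begin{align*}
z^r_{a,\lambda}&=\pi(w_{y_r})^{-1}\big(w_{y_r}\lambda w_{y_r}^{-1}\xi_a-\xi_a\big)\quad\text{(words evaluated in $F'_a$)},\\
v^r_{i,a}&=\epsilon(i,p_r,a)\,\pi\big(\gamma_{i,a}(\tilde e_r)s_{i,a}\big)v.
\end{align*}
Each $v^r_{i,a}$ is a unit vector, and $\|z^r_{a,\lambda}\|\leq2^{d(y_r)}D$.

\textbf{Cancellation.} Fix $r$, and let $\mu=\{i,j\}\in E_{p_r}$. Then
\[\langle v^r_{i,a},v^r_{j,a}\rangle=\epsilon(i,p_r,a)\epsilon(j,p_r,a)\,\big\langle v,\ \pi\big(s_{i,a}^{-1}\gamma_{i,a}(\tilde e_r)^{-1}\gamma_{j,a}(\tilde e_r)s_{j,a}\big)v\big\rangle.\]
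Changing the sign of $a_\mu$ does not change $Q(i,a)$ or $Q(j,a)$. By Proposition~\ref{prop:mixer}(4), it therefore does not change the last inner product. But it reverses the sign in front. Hence $\avg_a\langle v^r_{i,a},v^r_{j,a}\rangle=0$.

Averaging~\eqref{eq:graph} over $a$ now gives
\[\avg_a\ \avg_{\lambda\parallel p_r}\Big\|\avg_{i\in\lambda}v^r_{i,a}\Big\|^2\leq\delta^2.\]
By Cauchy--Schwarz, the $r$th term of~\eqref{eq:split} has absolute value at most $2^{d(y_r)}\delta D$. Summing over $r$ yields $\|g\xi-\xi\|\leq15\cdot2^{d(y)}\delta D$.
\end{proof}

\subsection{Crossing a transducer}

\begin{defn}[Carrying]
A transducer $Z$ \emph{carries} a tape tree $Y$ to a tape tree $Y'$ with \emph{overhead} $\kappa\geq0$ if there is a label-preserving map $Y\to Z$, taking the root to $o$, such that for each vertex $y$ of $Y$:
\begin{itemize}
\item there is a vertex $y'$ of $Y'$, with $d(y')\leq d(y)$, such that $w_{y'}$ is the output of the path from the root to $y$;
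\item if $Z=\mathrm{push}(\tau,s)$, there is also a vertex $y''$ with $w_{y''}=w_{y'}\eta_s$ and $d(y'')\leq d(y)+\kappa$.
\end{itemize}
\end{defn}

For example, the recoder carries every tape tree to itself with overhead $0$.

\begin{lem}\label{lem:cross}
Let $Z$ have marker length $L$, and let $t\in G_M$ conjugate $\pi_1(Z,o)\leq V$ into $V'$ by $\phi$. If $Z$ carries $Y$ to $Y'$ with overhead $\kappa$, then for all $\xi$,
\[D_V(t^{-1}\xi,Y)\leq5L\,2^\kappa\,D_{V'}(\xi,Y').\]
\end{lem}

\begin{proof}
Put $D=D_{V'}(\xi,Y')$. The word $g=w_ybw_y^{-1}$ labels a closed path at $o$, whose middle edge is a pad loop $e_b$. We have
\[tgt^{-1}=U\cdot w_{y'}\phi(e_b)w_{y'}^{-1}\cdot U^{-1},\qquad U=\prod_ew_{(e^-)'}\,u_e\,w_{(e^-)'}^{-1},\]
where $e$ runs along the path to $y$, and $u_e$ is the marker of its image in $Z$. Displacement is subadditive. So $U^{\pm1}$ moves $\xi$ by at most $L2^{d(y)}D$, by~\eqref{eq:geom}. The middle factor is a product of at most $3L$ pad letters, each conjugated by $w_{y'}$ or $w_{y''}$, so it moves $\xi$ by at most $3L2^{d(y)+\kappa}D$.
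\end{proof}

\begin{lem}[Trees along a run]\label{lem:trees}
Given a run of length $m$, there are tape trees $Y_0,\ldots,Y_m$, with $Y_0$ a point, such that the $j$th transducer of the run carries $Y_{j-1}$ to $Y_j$. The sum of the overheads is three times the cost of the run.
\end{lem}

\begin{proof}
Call an edge a \emph{$\tau$--edge} if its label is in $X_\tau$. Let $Y^\tau$ be the tree obtained from $Y$ by collapsing all the other edges.

At a push $\sigma=\mathrm{push}(\tau,s)$, first divide each $\tau$--edge into two halves, each with the same label and half the length. Then attach at each of the old vertices a new path labelled $\eta_s$, whose three edges have length $2^{h(\sigma)}$. The transducer carries the old tree to the new one with overhead $3\cdot2^{h(\sigma)}$.

We define the pops so as to maintain two properties: an operation on another stack does not change $Y^\tau$, and a matched pop on $\tau$ restores $Y^\tau$ to its state before the matching push. By induction, just before an unmatched pop there are no $\tau$--edges. We then map every vertex to $o$ and leave the tree unchanged.

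Just before a matched pop, by induction, $Y^\tau$ is as it was just after the matching push. So it consists of halved edges and attached paths labelled $\eta_s$. Map the halved edges around the petals of $\mathrm{pop}(\tau,s)$, and each attached path along $o\to o_{x_\tau}$ and the tail. Map the remaining edges of $Y$ to loops. Now collapse the first halves and the edges of the attached paths, which are exactly the edges with empty output, and double the lengths of the second halves. This restores $Y^\tau$. A path from the root that crosses a second half has already crossed the first, so no vertex moves further from the root. The transducer thus carries the old tree to the new one with overhead $0$.

Finally, an edge descended from a path attached at the push $\sigma$ has length $2^{h(\sigma)-r}$, where $r$ is the number of symbols currently above the one pushed by $\sigma$. So all lengths are at least $1$.
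\end{proof}

\subsection{The non-halting case}

\begin{proof}[Proof of Theorem~\ref{thmi:main}(3)]
In this proof, $C$ denotes constants depending only on $G_M$ and the action. Fix $k\geq1$. Proposition~\ref{prop:program} gives a run through vertices $v_0,\ldots,v_m$, with $k\leq m\leq ck$ and cost at most $ck$. Let $Y_0,\ldots,Y_m$ be the trees of Lemma~\ref{lem:trees}, with overheads $\kappa_1,\ldots,\kappa_m$. Let $V_j$ be the root group of the block of $v_j$. We construct points $\xi_m,\ldots,\xi_0$, and write $D_j=D_{V_j}(\xi_j,Y_j)$.

\textbf{The last point.} Put $\xi_m=0$. The word $w_ybw_y^{-1}$ has length at most $2d(y)+1\leq2\cdot2^{d(y)}$, so $D_m\leq C$.

\textbf{One step back.} Each leaf of the block of $v_{j-1}$ has an instruction edge corresponding to the $j$th edge of the run. Applying Lemma~\ref{lem:cross} to $\xi_j$ gives a point for each leaf, whose displacement with respect to $Y_{j-1}$ is at most $5L_22^{\kappa_j}D_j$.

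Now work towards the root of the block, using $Y_{j-1}$ throughout. At each of the $K$ levels, apply Lemma~\ref{lem:cross} to the recoders, and then Lemma~\ref{lem:average} to the mixers. By~\eqref{eq:q}, each level halves the bound. We arrive at a point $\xi_{j-1}$ which, by~\eqref{eq:K}, satisfies
\[D_{j-1}\leq2^{\kappa_j-(3c+1)}D_j.\]
This point is an average of translates of $\xi_j$ by elements of a fixed finite subset of $G_M$. So $\|\xi_{j-1}\|\leq\|\xi_j\|+C$.

\textbf{Conclusion.} Since $\sum_j\kappa_j\leq3ck$ and $k\leq m\leq ck$, we obtain $D_0\leq C2^{-k}$ and $\|\xi_0\|\leq Ck$. As $Y_0$ is a point, $\|g_M\xi_0-\xi_0\|\leq D_0$. Therefore, for all $n,k\geq1$,
\[\|g_M^n\cdot0\|\leq2\|\xi_0\|+nD_0\leq C(k+n2^{-k}).\]
Taking $k=\lceil\log_2n\rceil$ gives the logarithmic bound at the origin, and hence at every point.

Now let $G_M$ act on a CAT(0) cube complex, and let $x$ be a vertex. There is an affine isometric action on the $\ell^2$ space of the set of halfspaces for which $\|g\cdot0\|^2=2d_1(x,gx)$, where $d_1$ is the combinatorial metric; see~\cite{NibloRoller}. So $d_1(x,g_M^nx)=O(\log^2n)$. By Haglund's theorem~\cite{Haglund}, in the cubical subdivision $g_M$ either fixes a vertex or translates along a combinatorial geodesic. The estimate rules out the second alternative.
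\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Recognition problems}
We first record a consequence of Theorem~\ref{thmi:main}(3) for finite covers.

\begin{lem}\label{lem:virtual}
Suppose that $M$ does not halt. If $G'\leq G_M$ has finite index, then every homomorphism $\chi:G'\to\mathbb R$ vanishes on $\langle g_M\rangle\cap G'$.
\end{lem}

\begin{proof}
Induce the translation action of $G'$ on $\mathbb R$ to an isometric action of $G_M$ on $\mathbb R^{G_M/G'}$. An element of $G'$ outside $\ker\chi$ has linearly growing orbits there, so it is not a power of $g_M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:list}]
It suffices to show that $G_M$ has each property exactly when $M$ halts. If $M$ halts, then $G_M$ is cubulated and virtually special. This implies the remaining properties, using~\cite{HW} for (d) and~\cite{AgolRFRS} for (e).

Suppose that $M$ does not halt. Each of (a)--(d) provides a proper action of a finite-index subgroup on a CAT(0) cube complex, and so a proper action of $G_M$ on a finite power of that complex. This is impossible, since $g_M$ has infinite order and would fix a point. In an RFRS group, every nontrivial element has infinite order in the abelianisation of some finite-index subgroup containing it, so Lemma~\ref{lem:virtual} excludes (e). Finally, an action on a median space gives an action on a Hilbert space in which distances in an orbit are replaced by their square roots~\cite{CDH}. Cyclic subgroups of hyperbolic groups are undistorted, so (f) would give an orbit of $g_M$ growing like $\sqrt n$.
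\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:re}]
An enumeration would give an enumeration of the machines that do not halt.
\end{proof}

By contrast, the presentations of torsion-free cubulated groups can be enumerated, by listing the finite nonpositively curved cube complexes and applying Tietze transformations. So deciding whether a torsion-free hyperbolic group is cubulated is exactly as hard as the halting problem.

\subsection{Finite covers}
In a cubulated hyperbolic group, every element of infinite order has a power which has infinite order in the abelianisation of a finite-index subgroup~\cite{Agol,HW}. This cannot be made effective.

\begin{prop}\label{prop:index}
There is no recursive function $f$ with the following property: whenever a torsion-free cubulated hyperbolic group has a presentation of length $n$, each nontrivial generator has a power of infinite order in the abelianisation of a subgroup of index at most $f(n)$.
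\end{prop}

\begin{proof}
Given such an $f$ and a machine $M$, list the subgroups of $G_M$ of index at most $f(n)$. In the abelianisation of each, compute the image of the least positive power of $g_M$ that it contains. By Theorem~\ref{thmi:main}(2) and Lemma~\ref{lem:virtual}, one of these images has infinite order if and only if $M$ halts.
\end{proof}

Our obstruction bounds the growth of orbits in Hilbert space, but does not show that they are bounded, and the proof of Lemma~\ref{lem:average} uses flatness of the target. We therefore leave the following open.

\begin{question}
Suppose that $M$ does not halt. Does $G_M$ have the Haagerup property? Is it linear, or residually finite?
\end{question}

\end{document}
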